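# Optimal spherical cubes: convex tiles of area O(√n) and the sharp constant for cubical foams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a convex polytope of surface area $O(\sqrt n)$ whose integer translates tile $\mathbb R^n$. This order is optimal and answers a question of Naor and Regev. We also solve the cubical foam problem of Feige, Kindler and O'Donnell asymptotically: the least surface area of a not necessarily convex $\mathbb Z^n$-tile is $(2\sqrt2\,\pi+o(1))\sqrt n$.

## 1. Introduction

A *tile* is a Borel set $D\subset\mathbb R^n$ whose $\mathbb Z^n$-translates partition $\mathbb R^n$ up to null sets. Every tile has volume one. We measure surface area by the De Giorgi perimeter $\operatorname{Per}(D)$. This is at most $\mathcal H^{n-1}(\partial D)$, with equality for convex bodies and Lipschitz domains. Put

$$S_n=\inf\{\operatorname{Per}(D):D\text{ a tile}\},\qquad S_n^{\rm conv}=\inf\{\operatorname{Per}(K):K\text{ a convex tile}\}.$$

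The isoperimetric inequality and the cube give $(\sqrt{2\pi e}-o(1))\sqrt n\le S_n\le S_n^{\rm conv}\le 2n$.

### Previous results

*Free lattice.* If the lattice may vary, the optimal convex tile is known through dimension four. In dimension four it is the regular 24-cell, by Novaga and Song [NS1]. The same authors proved that the optimal area at unit volume is $(2\sqrt{\pi e}+o(1))\sqrt n\approx5.84\sqrt n$ in high dimensions [NS2].

*General $\mathbb Z^n$-tiles.* Feige, Kindler and O'Donnell [FKO] raised the problem of determining $S_n$ in connection with parallel repetition. Kindler, O'Donnell, Rao and Wigderson [KORW] constructed "spherical cubes", which show that $S_n\le4\pi\sqrt n$. Alon and Klartag [AK] gave another proof. (These papers count each interface once, so their bound reads $2\pi\sqrt n$.) The tiles are not convex, and the asymptotic constant remained unknown.

*Convex $\mathbb Z^n$-tiles.* Naor and Regev [NR] proved $S_n^{\rm conv}\le\sqrt n\,e^{O(\sqrt{\log n})}$. They asked whether $S_n^{\rm conv}=O(\sqrt n)$ [NR, Question 2]; see also [BM, Section 6]. The best previous bound is $O(\sqrt{n\log n})$, from [NS2].

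### New results

**Theorem 1.** For every $n$ there is a convex polytope $K\subset\mathbb R^n$ that tiles by $\mathbb Z^n$ and satisfies $\operatorname{Per}(K)\le C\sqrt n$, where $C$ is an absolute constant. Hence $S_n^{\rm conv}\asymp\sqrt n$.

**Theorem 2.** There is an absolute constant $C$ such that, for every $n$,

$$2\sqrt2\,\pi\sqrt n\,\bigl(1-Cn^{-1/5}\bigr)\le S_n\le 2\sqrt2\,\pi\sqrt n .$$

Both inequalities in Theorem 2 are new. The constant is $2\sqrt2\,\pi\approx8.89$. So the best cubical foam has asymptotically $\sqrt{2\pi/e}$ times the area of the best convex tile with a free lattice.

Theorem 1 also gives convex versions of two further results of [KORW].

**Corollary 3.** There is an absolute constant $C$ with the following properties.

(a) Every lattice $B\mathbb Z^n$, with $B$ invertible, has a convex fundamental domain with surface-to-volume ratio at most $C\|B^{-1}\|_{\rm HS}$.

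(b) There is a random tiling of $\mathbb R^n$ by $\mathbb Z^n$-translates of a convex polytope that separates any two points $x,x'$ with probability at most $C|x-x'|$.

For rectangular lattices, (a) is optimal up to the constant even among nonconvex domains [KORW].

### Methods

The polytope in Theorem 1 is the Voronoi cell of $\mathbb Z^n$ for a quadratic form. We split the coordinates into layers whose sizes shrink by a large factor $\rho$, and couple consecutive layers by $\sqrt2$ times an expander matrix. Sparse matrices were already used in [NR], and the cascade resembles Spielman's codes [Sp].

The coupling forces every facet vector to propagate through the layers until it fills a fixed fraction of one of them. The cofactor balance identity of [NS1] then bounds the total weight of the facets that do so in a given layer. Each layer costs a constant factor independent of $\rho$ and gains a factor $\sqrt\rho$, so the contributions to the area form a geometric series.

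For Theorem 2 we show that the squared area is asymptotically twice the least Fisher information of a density with almost disjoint integer translates. That least value is asymptotically $4\pi^2n$.

Throughout, $|\cdot|$ denotes Euclidean norm, Lebesgue measure or cardinality, according to context. Logarithms are natural.

## 2. The convex tile

### 2.1. Two standard lemmas

For a positive definite matrix $Q$, let

$$K_Q=\{x:\langle Qx,v\rangle\le\tfrac12\langle Qv,v\rangle\text{ for all }v\in\mathbb Z^n\}.$$

This is the Voronoi cell of $\mathbb Z^n$ for the inner product given by $Q$, so it is a convex polytope and a tile. Its facets are $F_z=K_Q\cap(K_Q+z)$, where $z$ ranges over a finite set $\mathcal R\subset\mathbb Z^n\setminus\{0\}$. The outer unit normal of $F_z$ is $\nu_z=Qz/|Qz|$. Put $w_z=\mathcal H^{n-1}(F_z)/|Qz|$, so that

$$\operatorname{Per}(K_Q)=\sum_{z\in\mathcal R}w_z|Qz|.\tag{1}$$

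**Lemma 4.** We have $|(Qz)_i|\le Q_{ii}$ for all $z\in\mathcal R$ and all $i$. Moreover,

$$\sum_{z\in\mathcal R}w_z\,zz^{\mathsf T}=2Q^{-1}.\tag{2}$$

*Proof.* The map $x\mapsto z-x$ preserves $F_z$, so the centroid of $F_z$ is $z/2$. In particular $z/2\in K_Q$, and the inequalities for $v=\pm e_i$ give the first claim. By the divergence theorem,

$$\mathrm{Id}=\int_{\partial K_Q}x\,\nu^{\mathsf T}\,d\mathcal H^{n-1}=\frac12\sum_{z\in\mathcal R} w_z\,zz^{\mathsf T}Q.\qquad\square$$

Identity (2) is the cofactor balance of [NS1, Lemma 3.1] in different coordinates.

**Lemma 5.** Let $r,m,N$ be positive integers with $N\le rm$, and let $\delta=1/(1000r^2)$. There is a matrix $A\in\{0,1\}^{m\times N}$, with at most $5$ ones in each column and at most $5r$ ones in each row, such that

$$|\operatorname{supp}Ax|\ge|\operatorname{supp}x|\quad\text{for every }x\in\mathbb R^N\text{ with }|\operatorname{supp}x|\le\delta N.$$

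*Proof.* Choose five independent uniformly random injections $[N]\to[m]\times[r]$. Put $A_{ki}=1$ if one of them sends $i$ into $\{k\}\times[r]$, and $A_{ki}=0$ otherwise. The row and column bounds hold by construction.

For a set $S$ of columns, let $\Gamma(S)$ be the set of rows having a one in some column of $S$. Let $1\le s\le\delta N$, so that $s\le m/(1000r)$. The probability that some $S$ of size $s$ has $|\Gamma(S)|\le3s$ is at most

$$\binom Ns\binom m{3s}\Bigl(\frac{3s}m\Bigr)^{5s}\le\Bigl(\frac{9e^4rs}{m}\Bigr)^s<2^{-s}.$$

These probabilities sum to less than one. So there is an $A$ with $|\Gamma(S)|\ge3|S|$ whenever $|S|\le\delta N$.

Let $u$ be the number of rows having exactly one $1$ in the columns of such an $S$. Counting ones gives $u+2(|\Gamma(S)|-u)\le5|S|$, so $u\ge|S|$. If $S=\operatorname{supp}x$, then $Ax$ is nonzero in each of these $u$ rows. $\square$

### 2.2. The quadratic form

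Fix $\rho=2^{26}$, $r=4\rho$ and $\delta=1/(1000r^2)$. Define $L$ by $\rho^L\le n<\rho^{L+1}$. Put $m_j=\lfloor n\rho^{-j}\rfloor$, and $n_j=m_j-m_{j+1}$ for $0\le j\le L$. Then $\sum_j n_j=n$ and $n_j\ge m_j/2>0$. For $1\le j\le L$ we have $m_{j-1}<\rho(m_j+1)\le2\rho m_j$. Hence

$$n_j\le n\rho^{-j},\qquad n_{j-1}\le rn_j,\qquad\delta n_L<1.\tag{3}$$

Write vectors in blocks as $z=(z_0,\dots,z_L)$, with $z_j\in\mathbb R^{n_j}$. For $1\le j\le L$, let $A_j$ be an $n_j\times n_{j-1}$ matrix given by Lemma 5. Define the invertible linear map $y=Mz$ by

$$y_0=z_0,\qquad y_j=z_j-\sqrt2\,A_jz_{j-1}\quad(1\le j\le L).$$

Let $\Theta$ be the diagonal matrix equal to $64^{-j}$ on block $j$, and set $Q=M^{\mathsf T}\Theta M$. Thus

$$\langle Qz,z\rangle=|z_0|^2+\sum_{j=1}^L64^{-j}\bigl|z_j-\sqrt2A_jz_{j-1}\bigr|^2.$$

The row and column bounds give $\|A_j\|_{\rm op}\le5\sqrt r$. Therefore

$$\|M\|_{\rm op}\le1+5\sqrt{2r}\le2^{17}.\tag{4}$$

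### 2.3. Proof of Theorem 1

We take $K=K_Q$. In Steps 1–4, fix $z\in\mathcal R$ and write $y=Mz$ and $s_j=|\operatorname{supp}z_j|$. Terms involving a block outside $\{0,\dots,L\}$ are read as zero.

**Step 1: $\|y\|_\infty\le4/3$.** Block $j$ of $Qz=M^{\mathsf T}\Theta y$ is

$$64^{-j}\Bigl(y_j-\tfrac{\sqrt2}{64}A_{j+1}^{\mathsf T}y_{j+1}\Bigr).$$

The diagonal entries of $Q$ in block $j$ are at most $64^{-j}(1+10/64)$. Each column of $A_{j+1}$ has at most five ones, so Lemma 4 gives

$$\|y_j\|_\infty\le1+\frac{10}{64}+\frac{5\sqrt2}{64}\|y_{j+1}\|_\infty.$$

If $\|y_{j+1}\|_\infty\le4/3$, the right side is at most $1+20/64<4/3$. The claim follows by downward induction on $j$.

**Step 2: supports propagate.** Each coordinate of $y_j$ has the form $a-\sqrt2\,b$, where the integers $a$ and $b$ are the corresponding coordinates of $z_j$ and $A_jz_{j-1}$. Since $4/3<\sqrt2$, Step 1 shows that $a=0$ forces $b=0$. Hence

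$$\operatorname{supp}(A_jz_{j-1})\subset\operatorname{supp}z_j,\qquad\operatorname{supp}y_j\subset\operatorname{supp}z_j.\tag{5}$$

By Lemma 5, $s_{j-1}\le\delta n_{j-1}$ therefore implies $s_{j-1}\le s_j$.

If $s_j\le\delta n_j$ held for all $j$, we would get $s_0\le\dots\le s_L\le\delta n_L<1$, contradicting $z\ne0$. Define the *level* of $z$ to be the least $J$ with $s_J>\delta n_J$. Then

$$s_0\le s_1\le\dots\le s_J.\tag{6}$$

**Step 3: an upper bound for $|Qz|$.** For every $j$ we have $s_j\le n\rho^{-J}$. For $j\ge J$ this follows from (3), and for $j<J$ it then follows from (6). By Step 1 and (5),

$$|\Theta y|^2\le\frac{16}9\,n\rho^{-J}\sum_{j\ge0}64^{-2j}\le2n\rho^{-J}.$$

Using (4) and $\sqrt\rho=2^{13}$, we obtain

$$|Qz|\le2^{17}\sqrt{2n}\;2^{-13J}.\tag{7}$$

**Step 4: a lower bound for $|y_J|$.** For $j\le J$, Step 1, (5) and (6) give

$$\|z_j\|_1\le\|y_j\|_1+5\sqrt2\,\|z_{j-1}\|_1\le\tfrac43s_J+8\|z_{j-1}\|_1.$$

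Hence $\|z_J\|_1\le2\cdot8^Js_J$.

Let $a\neq0$ be a coordinate of $z_J$, and let $a-\sqrt2\,b$ be the corresponding coordinate of $y_J$. Then $|a^2-2b^2|\ge1$ and $|a+\sqrt2\,b|\le2|a|+4/3\le4|a|$. It follows that

$$|a-\sqrt2\,b|\ge\frac1{4|a|}.$$

There are $s_J$ such coordinates, and the mean of $|a|$ over them is at most $2\cdot8^J$. By convexity of $t\mapsto t^{-2}$,

$$|y_J|^2\ge\frac{s_J}{16\,(2\cdot8^J)^2}\ge\delta n_J\,64^{-J-1}.\tag{8}$$

**Step 5: summation.** Multiplying (2) by $M$ on the left and $M^{\mathsf T}$ on the right gives

$$\sum_{z\in\mathcal R}w_z(Mz)(Mz)^{\mathsf T}=2\Theta^{-1}.$$

Taking the trace over block $J$,

$$\sum_{z\in\mathcal R}w_z|(Mz)_J|^2=2\cdot64^Jn_J.$$

Let $W_J$ be the sum of $w_z$ over all $z\in\mathcal R$ of level $J$. All terms in the last sum are nonnegative, so (8) gives $W_J\le2^7\delta^{-1}2^{12J}$. By (1) and (7),

$$\operatorname{Per}(K_Q)\le\sum_{J=0}^L2^{24}\delta^{-1}\sqrt{2n}\;2^{-J}\le2^{92}\sqrt n.\qquad\square$$

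### 2.4. Proof of Corollary 3

Let $R$ be a uniformly random signed permutation matrix. For every unit vector $\nu$ we have $\mathbb E\,(R\nu)(R\nu)^{\mathsf T}=\mathrm{Id}/n$.

(a) The polytope $BRK$ tiles by $B\mathbb Z^n$. Its surface-to-volume ratio is $\sum_z\mathcal H^{n-1}(F_z)\,|B^{-\mathsf T}R\nu_z|$. The expectation of this ratio is at most $\operatorname{Per}(K)\|B^{-1}\|_{\rm HS}/\sqrt n$.

(b) Translate the tiling by $RK$ by an independent uniform vector in $[0,1)^n$, and put $u=x-x'$. Given $R$, the probability that $x$ and $x'$ are separated is

$$|RK\setminus(RK+u)|\le\frac12\sum_z\mathcal H^{n-1}(F_z)\,|\langle R\nu_z,u\rangle|.$$

The expectation of the right side is at most $\operatorname{Per}(K)|u|/(2\sqrt n)$. $\square$

## 3. The upper bound in Theorem 2

As in [KORW], we use the smooth probability density

$$f(x)=\prod_{k=1}^n2\cos^2(\pi x_k)$$

on $\mathbb T^n=\mathbb R^n/\mathbb Z^n$. If $X$ has density $f$ and $V=\nabla\log f(X)$, then $\mathbb EV=0$ and $\mathbb E|V|^2=4\pi^2n$.

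The gain of a factor $\sqrt2$ over [KORW] comes from selecting cells by a Poisson race. This coupling and the formula for its agreement probability are known [MJ, LA]. We include the computation.

**The tile.** Let $(\xi_i,t_i)$, with $t_1<t_2<\cdots$, be a Poisson process of unit intensity on $\mathbb T^n\times(0,\infty)$. Let $i(x)$ be the least index maximizing $f(x-\xi_i)/t_i$, and put $E_i=\{x:i(x)=i\}$.

Almost surely the $\xi_i$ are dense. By compactness, the maximum is then bounded below on $\mathbb T^n$ by some $c>0$. Since $t_i\to\infty$, only finitely many $E_i$ are nonempty.

On $E_i$ we have $f(\cdot-\xi_i)\ge ct_i$. So $E_i$ lifts to a relatively compact subset of an open unit cube centered at a lift of $\xi_i$, and the lift has the same perimeter as $E_i$. The union $D$ of these lifts is a bounded tile, and

$$\operatorname{Per}(D)\le\sum_i\operatorname{Per}_{\mathbb T^n}(E_i).\tag{9}$$

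**The separation probability.** Fix $x,x'$ and write $p(\xi)=f(x-\xi)$ and $q(\xi)=f(x'-\xi)$. Apart from ties, which have probability zero, a point $(\xi,t)$ wins at both $x$ and $x'$ exactly when the process has no point $(\eta,s)$ with

$$s<t\max\{p(\eta)/p(\xi),\,q(\eta)/q(\xi)\}.$$

Define $\Delta(\xi)=\int|p(\eta)q(\xi)-q(\eta)p(\xi)|\,d\eta$. The Mecke formula gives

$$\mathbb P\bigl(i(x)=i(x')\bigr)=\int\Bigl(\int\max\Bigl\{\frac{p(\eta)}{p(\xi)},\frac{q(\eta)}{q(\xi)}\Bigr\}d\eta\Bigr)^{-1}d\xi=\int\frac{2pq}{p+q+\Delta}.$$

Since $\int(p+q)/2=1$ and $\Delta\ge|p-q|$, it follows that

$$\mathbb P\bigl(i(x)\ne i(x')\bigr)=\int\frac{(p-q)^2+(p+q)\Delta}{2(p+q+\Delta)}\le\frac12\int\Delta.\tag{10}$$

**The area.** Take $x'=x+\varepsilon u$ with $|u|=1$. Then $\int\Delta$ does not depend on $x$. As $\varepsilon\downarrow0$,

$$\frac1\varepsilon\int\Delta\ \longrightarrow\ \iint\bigl|\langle f(a)\nabla f(b)-f(b)\nabla f(a),u\rangle\bigr|\,da\,db=\mathbb E|\langle V-V',u\rangle|,$$

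where $V'$ is an independent copy of $V$. We also have

$$\sum_i\|\mathbf 1_{E_i}(\cdot+\varepsilon u)-\mathbf 1_{E_i}\|_{L^1}=2\,\bigl|\{x:i(x)\ne i(x+\varepsilon u)\}\bigr|.$$

Lower semicontinuity of total variation, Fatou's lemma and (10) now give

$$\mathbb E\sum_i|\partial_u\mathbf 1_{E_i}|(\mathbb T^n)\le\mathbb E|\langle V-V',u\rangle|.$$

Taking $u=e_1,\dots,e_n$ shows that the $E_i$ almost surely have finite perimeter. Hence $|\partial_u\mathbf 1_{E_i}|(\mathbb T^n)=\int_{\partial^*E_i}|\langle\nu,u\rangle|\,d\mathcal H^{n-1}$.

Now average over $u$ in the unit sphere. The average of $|\langle v,u\rangle|$ is $c_n|v|$, and the constant $c_n$ cancels. With (9), we obtain

$$\mathbb E\operatorname{Per}(D)\le\mathbb E|V-V'|\le\sqrt{2\,\mathbb E|V|^2}=2\sqrt2\,\pi\sqrt n.\qquad\square$$

## 4. The lower bound in Theorem 2

For a random vector $Y$ with density $q$, write

$$h(Y)=-\int q\log q,\qquad I(Y)=\int\frac{|\nabla q|^2}{q},\qquad \mathsf H(Y)=H\bigl(\lfloor Y\rfloor\bigm| Y\bmod\mathbb Z^n\bigr).$$

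Here $H(\cdot\mid\cdot)$ is conditional Shannon entropy, and the integer part is taken coordinatewise. The quantity $\mathsf H(Y)$ measures how much the integer translates of $q$ overlap.

From a tile of perimeter $P$ we construct a $Y$ with $\mathsf H(Y)=o(n)$ and $I(Y)\le(\frac12+o(1))P^2$. We then show that $\mathsf H(Y)=o(n)$ forces $I(Y)\ge(4\pi^2-o(1))n$.

### 4.1. Gaussian partitions

Let $\gamma$ be standard Gaussian measure and $\Phi$ the standard normal distribution function. Let $P_\gamma$ be perimeter weighted by the Gaussian density.

We use the Gaussian multi-bubble theorem of Milman and Neeman [MN] in the following form. Let $\Omega_1,\dots,\Omega_\ell$ be a Borel partition of $\mathbb R^n$ up to null sets, with $\ell\ge2$ and $v_k=\gamma(\Omega_k)>0$. There are real numbers $b_k$ such that the cells

$$C_k=\{x\in\mathbb R^\ell:x_k+b_k\ge x_j+b_j\text{ for all }j\}$$

have Gaussian measures $v_k$, and $\sum_kP_\gamma(\Omega_k)\ge\sum_kP_\gamma(C_k)$. The theorem is stated in [MN] for $\ell\le n+1$. Taking the product with a further Gaussian space removes this restriction.

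The next lemma and its proof are taken from [NS2, Section 2.1].

**Lemma 6.** There is an absolute constant $C_0>0$ such that every countable Borel partition $(\Omega_k)$ of $\mathbb R^n$, with $v_k=\gamma(\Omega_k)>0$, satisfies

$$\sum_kP_\gamma(\Omega_k)\ge\sqrt2\Bigl(\sum_kv_k\sqrt{2\log(1/v_k)}-C_0\Bigr).$$

*Proof.* For $t\ge1$, let $m(t)$ be the mean of the law with distribution function $\Phi^t$. The function $m$ is increasing and $m(1)=0$. For integer $t$ it is the expected maximum of $t$ independent standard Gaussians. The classical estimate for this maximum gives $m(t)\ge\sqrt{2\log t}-C_0$ for all $t\ge1$. It therefore suffices to prove

$$\sum_kP_\gamma(\Omega_k)\ge\sqrt2\sum_kv_k\,m(1/v_k).\tag{11}$$

First suppose that the partition is finite. Let $G$ be a standard Gaussian vector in $\mathbb R^\ell$, and let $\kappa$ be the index maximizing $G_k+b_k$. Every outer unit normal of $C_k$ has $k$th coordinate $-1/\sqrt2$. Gaussian integration by parts thus gives $\sum_kP_\gamma(C_k)=\sqrt2\,\mathbb EG_\kappa$.

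Let $\kappa'$ be the index maximizing $\Phi(G_k)^{1/v_k}$. Direct integration gives

$$\mathbb P(\kappa'=k,\ G_k\le t)=v_k\Phi(t)^{1/v_k}.$$

So $\kappa'$ has the same law as $\kappa$, and $\mathbb EG_{\kappa'}=\sum_kv_km(1/v_k)$. Taking expectations in $G_\kappa+b_\kappa\ge G_{\kappa'}+b_{\kappa'}$ proves (11).

For an infinite partition, merge all but finitely many cells. This does not increase the left side of (11), and the merged cell contributes a nonnegative amount to the right side. Then let the number of retained cells tend to infinity. $\square$

### 4.2. From area to Fisher information

**Proposition 7.** There is an absolute constant $C_1$ with the following property. Let $D$ be a tile with $P=\operatorname{Per}(D)<\infty$, and let $a\ge1$. Then there is a random vector $Y$ with a smooth positive density such that

$$I(Y)\le\Bigl(\frac12+\frac{C_1}a\Bigr)P^2,\qquad\mathsf H(Y)\le C_1a^2.$$

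*Proof.* Let $Z$ be a standard Gaussian vector, put $\sigma=a/P$, and let $\varphi_\sigma$ be the density of $\sigma Z$. Set

$$p=\mathbf 1_D*\varphi_\sigma,\qquad F=\sqrt{2\log(1/p)}.$$

Then $p$ is a smooth probability density with $0<p<1$.

**The mean of $F$.** For fixed $y$, the sets $\Omega_k=(D-y-k)/\sigma$, $k\in\mathbb Z^n$, partition $\mathbb R^n$ up to null sets. They satisfy

$$\gamma(\Omega_k)=p(y+k),\qquad P_\gamma(\Omega_k)=\sigma\int_{\partial^*D}\varphi_\sigma(x-y-k)\,d\mathcal H^{n-1}(x).$$

Apply Lemma 6 and integrate over $y\in[0,1)^n$. The left side integrates to $\sigma P=a$. Hence

$$\int_D\mathbb EF(u+\sigma Z)\,du=\int_{\mathbb R^n}pF\le b:=\frac a{\sqrt2}+C_0.$$

By Markov's inequality, $\mathbb EF(u+\sigma Z)\le b+1$ on a subset of $D$ of measure at least $1/(b+1)$. Choose a bounded Borel part $D'$ of this subset with $|D'|\ge1/(2b+2)$.

**The second moment of $F$.** Let $v=\sigma\nabla p(y)/p(y)$, which equals $\mathbb E[Z\mid y+\sigma Z\in D]$. Jensen's inequality gives

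$$e^{|v|^2}\le\mathbb E\bigl[e^{\langle v,Z\rangle}\bigm| y+\sigma Z\in D\bigr]\le e^{|v|^2/2}/p(y).$$

So $|v|\le F(y)$, which says that $\sigma|\nabla F|\le1$. By the Gaussian Poincaré inequality, $F(u+\sigma Z)$ has variance at most one. Therefore

$$\mathbb EF(u+\sigma Z)^2\le(b+1)^2+1\qquad(u\in D').\tag{12}$$

**Entropy.** Let $U$ be uniform on $D'$ and independent of $Z$. Put

$$Y_t=U+\sqrt t\,Z,\qquad Y=Y_{\sigma^2},\qquad g=h(Y)-h(U).$$

Nonnegativity of relative entropy gives $h(Y)\le-\mathbb E\log p(Y)=\frac12\mathbb EF(Y)^2$. Since $h(U)=\log|D'|$, (12) yields

$$g\le\frac{(b+1)^2+1}2+\log(2b+2)\le\frac{a^2}4+Ca,\tag{13}$$

with $C$ absolute.

We use three standard facts about the heat flow: $h(Y_t)\ge h(U)$, the function $t\mapsto I(Y_t)$ is nonincreasing, and $\frac d{dt}h(Y_t)=\frac12I(Y_t)$ for $t>0$ (de Bruijn's identity). Together they give $\sigma^2I(Y)\le2g$. With (13) and $\sigma=a/P$, this is the first assertion.

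Let $T=Y\bmod\mathbb Z^n$. Since $D$ is a tile, $D'$ projects injectively to the torus up to a null set. Adding independent noise on the torus does not decrease entropy, so

$$h(T)\ge h(U\bmod\mathbb Z^n)=h(U).$$

Hence $\mathsf H(Y)=h(Y)-h(T)\le g$. With (13), this is the second assertion. $\square$

### 4.3. An entropic Wirtinger inequality

**Proposition 8.** If $Y$ has a smooth positive density $q$ on $\mathbb R^n$, then

$$I(Y)\ge4\pi^2n\Bigl(1-6\bigl(\mathsf H(Y)/n\bigr)^{1/3}\Bigr).$$

*Proof.* We may assume that $I(Y)$ and $\mathsf H(Y)$ are finite.

First let $n=1$. From almost every coset $x+\mathbb Z$, select the leftmost point at which $q$ is largest. The selected points form a measurable set $E$ with $|E|=1$. Put $\varepsilon=\int_{\mathbb R\setminus E}q\in(0,1)$. The Shannon entropy of a probability vector $(\alpha_k)$ is at least $-\log\max_k\alpha_k\ge1-\max_k\alpha_k$. Averaging over cosets gives $\varepsilon\le\mathsf H(Y)$.

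Let $\psi=\sqrt q$ and $\tau=\varepsilon^{1/3}$. The open set $\{\psi>\tau\}$ has measure at most $1+\varepsilon/\tau^2=1+\tau$. Wirtinger's inequality on each of its component intervals gives

$$\|\psi'\|_2\ge\frac\pi{1+\tau}\|(\psi-\tau)_+\|_2.$$

Restricting to $E$,

$$\|(\psi-\tau)_+\|_2\ge\|\psi\|_{L^2(E)}-\tau=\sqrt{1-\varepsilon}-\tau\ge1-2\tau.$$

Thus $\|\psi'\|_2\ge\pi(1-3\tau)$, and so $I(Y)=4\|\psi'\|_2^2\ge4\pi^2(1-6\tau)$. This proves the case $n=1$.

For general $n$, write $N=\lfloor Y\rfloor$ and $T=Y\bmod\mathbb Z^n$. Apply the one-dimensional case to the conditional law of $Y_i$ given the other coordinates. Averaging, and using concavity of the cube root, gives

$$\int\frac{(\partial_iq)^2}q\ge4\pi^2\bigl(1-6H_i^{1/3}\bigr),\qquad H_i=H\bigl(N_i\bigm|T,(N_j)_{j\ne i}\bigr).$$

Conditioning reduces entropy, so the chain rule gives

$$\sum_iH_i\le\sum_iH(N_i\mid T,N_1,\dots,N_{i-1})=\mathsf H(Y).$$

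Sum over $i$ and use concavity once more. $\square$

### 4.4. Conclusion

Let $D$ be a tile of finite perimeter $P$. Propositions 7 and 8 give, for every $a\ge1$,

$$\Bigl(\frac12+\frac{C_1}a\Bigr)P^2\ge4\pi^2n\Bigl(1-6\bigl(C_1a^2/n\bigr)^{1/3}\Bigr).$$

Taking $a=n^{1/5}$ yields $P^2\ge8\pi^2n(1-Cn^{-1/5})$. Together with Section 3, this proves Theorem 2. $\square$

## 5. Remaining questions

We have not optimized the constant $2^{92}$ in Theorem 1, and we do not know whether $S_n^{\rm conv}/S_n\to1$.

By Cauchy's formula, the mean hyperplane projection of our convex tile has volume $O(1)$. We do not claim this bound in every direction. For the largest projection, the best known bound remains the $O(\sqrt{\log n})$ of [NS2].
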